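\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem*{corollary}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newcommand{\mC}{\mathbb C}
\newcommand{\mZ}{\mathbb Z}
\newcommand{\mR}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\st}{\mathsf t}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator*{\res}{Res}

\title{Factorization of correlation functions\\ in the eight-vertex model and the XYZ chain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Boos, Jimbo, Miwa, Smirnov and Takeyama conjectured in 2005 that the correlation functions of the eight-vertex model are polynomials in three functions, with coefficients built from theta functions. For every crossing parameter of infinite order we prove that the elliptic reduced qKZ equations have a unique solution of this form, and we give it explicitly. We then prove that the same polynomials give all correlation functions in the nondegenerate eigenstates of a periodic XYZ chain of any length, and in the infinite chain at any temperature. Such results were known for the XXX and XXZ chains.
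\end{abstract}

{\small\tableofcontents}

\section{Introduction}

In \cite{B8} H. Boos, M. Jimbo, T. Miwa, F. Smirnov and Y. Takeyama proposed a formula for the correlation functions of Baxter's eight-vertex model \cite{Bax72}. The model is defined by
\begin{equation}\label{R}
R(x)=\frac12\sum_{a=0}^3\frac{\theta_{a+1}(x+\eta/2)}{\theta_{a+1}(\eta/2)}\,\sigma_a\otimes\sigma_a ,
\end{equation}
where $\theta_1,\dots,\theta_4$ are the Jacobi theta functions of modulus $\tau$, $\sigma_0=1$, and $\sigma_1,\sigma_2,\sigma_3$ are the Pauli matrices. We assume throughout that $\eta\notin\mathbb Q+\tau\mathbb Q$. A chain with sites $\mathbf 1,\dots,\mathbf L$ has the monodromy matrix and the commuting transfer matrices
\begin{equation}\label{T}
T_i(u)=R_{i\mathbf L}(u-\xi_L)\cdots R_{i\mathbf 1}(u-\xi_1),\qquad t(u)=\tr_iT_i(u).
\end{equation}
By a \emph{state} we mean a linear functional on the operators of the chain such that
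\[
\langle1\rangle=1,\qquad \langle t(u)A\rangle=\langle A\,t(u)\rangle=\Lambda(u)\langle A\rangle,\qquad
\langle\sigma_a^{\otimes L}A\,\sigma_a^{\otimes L}\rangle=\langle A\rangle
\]
with $\Lambda\not\equiv0$. The main example is the normalized trace against the spectral projector of an eigenvalue of the least possible multiplicity, which is one for even $L$ and two for odd $L$. We call these states \emph{nondegenerate}. The correlation functions are the entries of the density matrices
\begin{equation}\label{D}
D_n(u_1,\dots,u_n)=\frac{\langle T_1(u_1)\cdots T_n(u_n)\rangle}{\Lambda(u_1)\cdots\Lambda(u_n)}\in\End(\mC^2)^{\otimes n}.
\end{equation}
For the dominant eigenvalue they describe the inhomogeneous eight-vertex model on a cylinder. If all $\xi_m=0$ and $n\le L$, then $D_n(0,\dots,0)$ is the reduced density matrix of $n$ adjacent spins of the XYZ chain.

On the infinite lattice, the corner transfer matrix method leads to the reduced quantum Knizhnik--Zamolodchikov (qKZ) equations for $D_n$ \cite{JMN} and to multiple integral formulas \cite{LP}. H. Boos and V. Korepin \cite{BK} noticed that for the XXX chain such integrals break up into products of single ones. This factorization was established for the ground states of the XXX and XXZ chains in \cite{BXXX,BXXZ}. It was conjectured for finite temperature and finite length in \cite{BGKS,DGHK}, and proved in that generality for the six-vertex model by M. Jimbo, T. Miwa and F. Smirnov \cite{JMS}. Their proof uses the $U(1)$ symmetry, a twist by this symmetry, and the behaviour at infinite spectral parameter. None of these is available for (\ref{R}).

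The eight-vertex formula of \cite{B8} (see also \cite{Balg}) is a polynomial in three logarithmic derivatives of the partition function per site. Its authors conjectured that it solves the reduced qKZ equations and that it gives the correlation functions. We know of no earlier proof of factorization for general $n$ in the elliptic case.

\paragraph{Purpose of the paper.} We prove that
\begin{equation}\label{main}
D_n=\sum_{k=0}^{\lfloor n/2\rfloor}2^{2k-n}\sum\Omega_{i_1j_1}\cdots\,\Omega_{i_kj_k}(1).
\end{equation}
The inner sum is over disjoint pairs $i_p<j_p$ with $i_1<\dots<i_k$. The operator $\Omega_{ij}$ is linear in three scalar functions $\omega_a(u_i,u_j)$, which are read off from $D_2$. Its coefficients depend neither on the chain nor on the state. Theorem \ref{th1} says that (\ref{main}) is the only factorized solution of the reduced qKZ equations. Theorem \ref{th2} says that it holds for finite chains, and the Corollary extends it to the infinite chain at all temperatures.

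The method comes from the proof of $R$-matrix identities by M. Matushko and A. Zotov \cite{MZ}, which is a matrix version of an argument of S. Ruijsenaars \cite{Ru}. There a noncommutative expression is treated as a function of one spectral parameter. Some of its poles cancel under a transposition, and the remaining residues reduce to the same identity with two sites fewer. The expression then vanishes by Liouville's theorem on an enlarged torus. We apply this scheme to the difference of the two sides of (\ref{main}). For that we extend it to functions with unipotent monodromy, and to functions with additional poles at the zeros of $\Lambda$.

The shape of (\ref{main}), the three derivatives behind $\omega_a$, and the use of transfer matrices with an auxiliary space of complex dimension are ideas of \cite{B8}. We construct these transfer matrices from Baxter's equation rather than from the Sklyanin algebra, and we have not compared the two sets of coefficients term by term. We also do not compute $\omega_a$ in the thermodynamic limit; see the end of Section \ref{ex}.

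\section{Density matrices and reduced qKZ equations}

This section fixes the notation and states three lemmas, which are proved in Appendix B. The word \emph{generic} means outside a countable union of proper analytic subsets.

\paragraph{$R$-matrix and monodromy.} Put $\theta=\theta_1$, $[x]=\theta(x)/\theta(\eta)$ and $\Gamma=\mZ+\tau\mZ$. For $\gamma=\gamma_1+\gamma_2\tau\in\Gamma$ put $\sigma_\gamma=\sigma_1^{\gamma_1}\sigma_3^{\gamma_2}$. Let $P$ be the permutation, $P^-=(1-P)/2$ and $\check R=PR$. For a $2\times2$ matrix write $a^\#=\tr(a)-a$. This operation reverses products, and
\[
(a\otimes1)P^-=(1\otimes a^\#)P^-,\qquad P^-(a\otimes1)=P^-(1\otimes a^\#).
\]
In a tensor product, $\#$ acts on the first factor only. Besides the Yang--Baxter equation, (\ref{R}) satisfies
\begin{equation}\label{Rp}
\begin{gathered}
R(0)=P,\qquad R(-\eta)=-2P^-,\qquad R(x)^\#=-R(-x-\eta),\\
R(x)R(-x)=[\eta+x][\eta-x],\qquad \det R(x)=[x+\eta]^3[x-\eta].
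\end{gathered}
\end{equation}
The shift $x\to x+\gamma$ conjugates $R(x)/\theta(x+\eta/2)$ by $\sigma_\gamma$ in either one of the two factors.

Put $d(u)=\prod_m[u-\xi_m]$ and $\Delta(u)=d(u+\eta)d(u-\eta)$. Then $T_0(u-\eta)^\#T_0(u)=\Delta(u)$. Together with $R_{01}T_0T_1=T_1T_0R_{01}$ this gives
\begin{equation}\label{qdet}
P^-T_0(u-\eta)T_1(u)=T_1(u)T_0(u-\eta)P^-=\Delta(u)P^-.
\end{equation}
At $u=\xi_1$ we have $t(\xi_1)=R_{\mathbf{1L}}(\xi_1-\xi_L)\cdots R_{\mathbf{12}}(\xi_1-\xi_2)$ and
\begin{equation}\label{inv}
T_0(\xi_1)=P_{0\mathbf1}t(\xi_1),\qquad T_0(\xi_1-\eta)^\#=t(\xi_1-\eta)P_{0\mathbf1},\qquad t(\xi_1)t(\xi_1-\eta)=\Delta(\xi_1).
\end{equation}
For generic $\xi_m$, conjugation by $R$-matrices reorders the sites and preserves (\ref{D}). So any site can play the role of $\mathbf 1$. We call the parameters \emph{real} if $\tau,\xi_m\in i\mR$ and $\eta\in\mR$. In that case $t(u)^\dagger=(-1)^Lt(-\bar u-\eta)$, and the $t(u)$ are commuting normal operators.

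\paragraph{Reduced qKZ equations.} Let $\Psi$ be a function of $u=u_0,u_1,\dots,u_n$ with values in operators on the spaces $0,1,\dots,n$. Put $x_j=u-u_j$ and $M=R_{0n}(x_n)\cdots R_{01}(x_1)$, and define
\begin{align*}
(s_i\Psi)(\dots,u_{i+1},u_i,\dots)&=\check R_{i,i+1}(u_i-u_{i+1})\,\Psi(u_0,\dots,u_n)\,\check R_{i,i+1}(u_i-u_{i+1})^{-1},\\
(\cA\Psi)(u-\eta,u_1,\dots,u_n)&=\bigl(M\,\Psi(u,u_1,\dots,u_n)\bigr)^\#(M^{-1})^\# .
\end{align*}
The $s_i$ generate an action of the symmetric group, and $\cA$ commutes with $s_1,\dots,s_{n-1}$. The reduced qKZ system for a sequence $D_0=1,D_1,D_2,\dots$ consists of four conditions.
\begin{itemize}
\item[(P)] $D_n$ commutes with $\sigma_a^{\otimes n}$, and the shift of a variable by $\gamma\in\Gamma$ conjugates it by $\sigma_\gamma$ in the corresponding space.
\item[(E)] $s_iD_{n+1}=D_{n+1}$ for $0\le i<n$.
\item[(R)] $\tr_0D_{n+1}=D_n(u_1,\dots,u_n)$ and $\tr_nD_{n+1}=D_n(u_0,\dots,u_{n-1})$.
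\item[(Q)] $\cA D_{n+1}=D_{n+1}$.
\end{itemize}
On a finite chain (Q) survives only at special points, as B. Aufgebauer and A. Kl\"umper \cite{AK} showed for the six-vertex model.

\begin{lemma}\label{Ldis}
For generic $\xi_m$ the matrices {\rm(\ref{D})} satisfy {\rm(P), (E), (R)}. Moreover $D_{n+1}(u-\eta,\dots)=(MD_{n+1}(u,\dots))^\#(M^{-1})^\#$ at $u=\xi_1,\dots,\xi_L$.
\end{lemma}

\paragraph{Three functions.} Consider the vector fields
\[
\delta_0=\partial_x,\qquad \delta_1=x\partial_x+\eta\partial_\eta+\tau\partial_\tau,\qquad \delta_2=-\partial_\tau ,
\]
and put
\begin{equation}\label{om}
\begin{gathered}
\chi_a(x)=R(x)^{-1}\delta_aR(x)-\tfrac14\,\delta_a\log\det R(x),\qquad
\omega_a(u,v)=\tr\bigl(\chi_a(u-v)D_2(u,v)\bigr),\\
p_a(x)=\frac14\,\delta_a\log\frac{\theta(x+\eta)\theta(x-\eta)^3}{\theta(x)^3\theta(x-2\eta)},\qquad
Y(u)=\frac{\Delta(u)}{\Lambda(u)\Lambda(u-\eta)} .
\end{gathered}
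\end{equation}
On $\mZ\eta$ the functions $p_1,p_2$ are regular. The function $p_0$ has simple poles at $-\eta,0,\eta,2\eta$, with residues $\frac14,-\frac34,\frac34,-\frac14$. We set $\gamma_0=0$, $\varepsilon_0=1$ and $\varepsilon_1=\varepsilon_2=-1$.

\begin{lemma}\label{Lom}
For generic $\xi_m$,
\begin{gather*}
\omega_a(v,u)=\varepsilon_a\omega_a(u,v),\qquad \omega_a(u+\gamma,v)=\omega_a(u,v)+\gamma_a\omega_0(u,v),\\
\omega_a(\xi_m,v)+\omega_a(\xi_m-\eta,v)=p_a(\xi_m-v).
\end{gather*}
The poles of $\Lambda(u)\omega_a(u,v)$ in $u$ lie in $v\pm\eta+\Gamma$. At $u=v-\eta$ and $u=v+\eta$ the functions $\omega_1,\omega_2$ are regular, and $\omega_0$ has at most simple poles, with residues $\frac14-Y(v)$ and $Y(v+\eta)-\frac14$.
\end{lemma}

\paragraph{Adjoint monodromy.} Let $\cV$ be the space of operators on the spaces $1,\dots,n$. Write $M=\sum e_\alpha\otimes m_\alpha$ and $M^{-1}=\sum e_\beta\otimes m'_\beta$, with $2\times2$ matrices $e_\alpha$. For $v\in\cV$ put
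\[
\cT(u)(a\otimes v)=\sum e_\beta e_\alpha a\otimes m_\alpha v\,m'_\beta .
\]
Thus $\cT$ is a $2\times2$ matrix with entries in $\End\cV$. Denote its trace by $\st(u)\in\End\cV$. Directly from the definition,
\begin{equation}\label{Tp}
(M\Psi)^\#(M^{-1})^\#=(\cT\Psi)^\#,\qquad \tr_0(\cT\Psi)=\tr_0(M\Psi M^{-1}),\qquad \tr_n(\cT\Psi)=\cT\tr_n\Psi ,
\end{equation}
where the last $\cT$ is the one for $n-1$ spaces. Identify the matrices $b$ in the space $j$ with the vectors $(b\otimes1)s$ of a pair of spaces $j,\bar j$, where $s$ spans the image of $P^-$. Then
\begin{equation}\label{Tad}
\cT(u)=\frac{R_{0\bar1}(x_1-\eta)\cdots R_{0\bar n}(x_n-\eta)\,R_{0n}(x_n)\cdots R_{01}(x_1)}{h(u+\eta)h(u-\eta)},\qquad h(u)=\prod_{j=1}^n[u-u_j].
\end{equation}
Hence $\cT(u-\eta)^\#\cT(u)=1$. As $\cT+\cT^\#=\st$, the equation
\begin{equation}\label{first}
\psi(z-\eta)=\cT(z)\psi(z)
\end{equation}
implies Baxter's equation (cf.\ \cite{CT})
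\begin{equation}\label{TQ}
\psi(z+\eta)+\psi(z-\eta)=\st(z)\psi(z).
\end{equation}

Let $\Sigma_\gamma\in\End\cV$ be the conjugation by $\sigma_\gamma^{\otimes n}$. Then $\cT(z+\gamma)=\Sigma_\gamma\cT(z)\Sigma_\gamma$. So $\Gamma$ acts on the solutions of both equations by the operators $1+N_\gamma$, where
\[
(N_\gamma\psi)(z)=\Sigma_\gamma\psi(z+\gamma)-\psi(z).
\]
Let $\cU$ be the ring of polynomials in $z$ and $\zeta(z)=\theta'(z)/\theta(z)$ with $2\Gamma$-periodic meromorphic coefficients. We say that a matrix function lies in $\cU$ if its entries do.

\begin{lemma}\label{LK}
For generic $u$, equation {\rm(\ref{TQ})} has a unique $\End\cV$-valued solution $K(\cdot,u)$ in $\cU$ with $K(u,u)=0$ and $K(u+\eta,u)=1$. It satisfies $N_\gamma N_{\gamma'}K(\cdot,u)=0$ for all $\gamma,\gamma'\in\Gamma$. The function $h(z)h(u)K(z,u)$ is entire in $z,u,u_1,\dots,u_n$ and continuous in $\tau,\eta$.
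\end{lemma}

Up to normalization, $K(u+k\eta,u)$ is the fused transfer matrix with a $k$-dimensional auxiliary space. The proof obtains $K$ from a finite linear system built from theta functions, their derivatives and their arguments.

\section{Factorization}

\subsection{Statement}

Introduce symbols $\varpi_a(x)$, $a=0,1,2$, subject to the rules
\begin{equation}\label{rules}
\varpi_a(-x)=\varepsilon_a\varpi_a(x),\quad \varpi_a(x+\gamma)=\varpi_a(x)+\gamma_a\varpi_0(x),\quad \varpi_a(x)+\varpi_a(x-\eta)=p_a(x).
\end{equation}
The rules are consistent, because $p_a(\eta-x)=\varepsilon_ap_a(x)$ and $p_a(x+\gamma)=p_a(x)+\gamma_ap_0(x)$. A \emph{factorized expression} is a formal linear combination, with meromorphic matrix coefficients, of the monomials $\prod_p\varpi_{a_p}(u_{i_p}-u_{j_p})$ with disjoint pairs $i_p<j_p$. Permutations and shifts of the variables act on such expressions through (\ref{rules}). So (P), (E), (R), (Q) make sense for them.

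If $N_\gamma N_{\gamma'}\psi=0$ for all $\gamma,\gamma'$, we write
\[
\psi^{(0)}=\psi,\qquad \psi^{(1)}=-N_1\psi,\qquad\psi^{(2)}=-N_\tau\psi .
\]
For an operator $c$ on the spaces $2,\dots,n$ define the function of $u$
\begin{equation}\label{X}
X(c)=K(u,u_1-\eta)\res_{z=u_1-\eta}\cT(z)(1\otimes1\otimes c).
\end{equation}
Now take any list of variables and two of them, $u_i$ and $u_j$ with $i<j$. Let $\mathcal R_{ij}$ be the product of matrices $\check R$ which, as in (E), moves $u_i,u_j$ to the first two places and keeps the order of the others. Put
\[
\Omega_{ij}(c)=\mathcal R_{ij}^{-1}\Bigl(\,\sum_{a=0}^2\varpi_a(u_i-u_j)\,X(c)^{(a)}\Bigr)\mathcal R_{ij},
\]
where $X$ is evaluated on the reordered list. In (\ref{main}), each $\Omega$ is built on the list of variables not used by the factors to its left.

\begin{theorem}\label{th1}
The system {\rm(P), (E), (R), (Q)} has exactly one solution $\cD_n$, $n\ge0$, in factorized expressions. It is given by the right side of {\rm(\ref{main})}.
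\end{theorem}

In particular, any three meromorphic functions obeying the first and the third rule in (\ref{rules}) give a meromorphic solution of (E), (R), (Q).

\begin{theorem}\label{th2}
Let $L$ be arbitrary and $\tau,\eta,\xi_1,\dots,\xi_L$ generic. For every state and every $n$, the matrix $D_n$ is obtained from $\cD_n$ by substituting $\omega_a(u_i,u_j)$ for $\varpi_a(u_i-u_j)$. For nondegenerate states this holds for all $\tau$ and $\xi_m$ and all $\eta\notin\mathbb Q+\tau\mathbb Q$.
\end{theorem}

For $\tau\in i\mR$ and real irrational $\eta$, consider the XYZ Hamiltonian $H=\sum_m\check R'_{m,m+1}(0)$. Let $\langle\cdot\rangle_\beta$ be its equilibrium state on the infinite chain, $\beta\in\mR$.

\begin{corollary}
There are local operators $O_a^{kl}$, $k,l\ge0$, with the following property. For every operator $A$ on $n$ adjacent sites there is a polynomial $\mathcal P_A$ of degree at most $n/2$ such that, for all $\beta$,
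\[
\langle A\rangle_\beta=\mathcal P_A\bigl(\langle O_a^{kl}\rangle_\beta:\ a=0,1,2,\ k+l\le n(n-1)/2\bigr).
\]
The same identity holds in the ground states obtained as limits $\beta\to\pm\infty$.
\end{corollary}

The proof first solves (Q) in one variable. Uniqueness of that solution yields the other conditions. The result is then compared with $D_n$ by examining poles.

\subsection{Auxiliary lemmas}

Let $u_1,\dots,u_n$ be generic. Let $\cS$ be the space of solutions of (\ref{first}) that lie in $\cU$ and take values in $\End(\mC^2)\otimes\cV$. Put
\[
G(u)Z=K(\cdot,u-\eta)Z-K(\cdot,u)\cT(u)Z .
\]
By (\ref{TQ}), on the progression $u+\mZ\eta$ this function is the solution of (\ref{first}) with value $Z$ at $u$. Lemma \ref{LU}(c) shows that it lies in $\cS$, and that $G(u)$ is the inverse of evaluation at a generic point $u$. Consequently $N_\gamma N_{\gamma'}=0$ on $\cS$. The elements of $\cS$ have at most simple poles, located in $u_j+\Gamma$, and
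\begin{equation}\label{GG}
G(u)=G(u-\eta)\cT(u)=G(u+\eta)\cT(u)^\# .
\end{equation}
The poles of $G(u)$ are simple. Modulo $\Gamma$ they lie at $u_j-\eta$, $u_j$, $u_j+\eta$.

For a function $\Psi(u)$ put $\widehat\Psi(u)=G(u)\Psi(u)\in\cS$. The condition $N_\gamma\Psi=0$ becomes
\[
\widehat\Psi(u+\gamma)=(1-N_\gamma)\widehat\Psi(u).
\]
We call $\cS$-valued functions with this property \emph{equivariant}. They lie in $\cU$ by Lemma \ref{LU}(d). If $f_a(u+\gamma)=f_a(u)+\gamma_af_0(u)$ and $\rho\in\cS$, then $\sum_af_a(u)\rho^{(a)}$ is equivariant.

Define three maps which merge the spaces $0$ and $1$ into one space:
\[
\mu_-(a\otimes b\otimes c)=b^\#a\otimes c,\qquad \mu_+(a\otimes b\otimes c)=ba\otimes c,\qquad \pi(Z)=\tr_1(M_1ZM_1^{-1}),
\]
where $M_1=R_{1n}(u_1-u_n)\cdots R_{12}(u_1-u_2)$. The next four lemmas are proved in Appendix B.

\begin{lemma}\label{Lres}
There is a linear map $\Xi$ with values in $\cS$ such that the residues of $G(u)$ at $u_1-\eta$, $u_1$, $u_1+\eta$ are $-\Xi\mu_-$, $\Xi\pi$, $-\Xi\mu_+$. One has $\Xi(1\otimes c)=X(c)$.
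\end{lemma}

\begin{lemma}\label{Luni}
Let $E$ be a factorized expression in $u,u_1,\dots,u_n$ and possibly further variables, with $N_\gamma E=0$ in the variable $u$. Then $E=0$ if
\[
E(u-\eta)+\cT(u)E(u)=0\qquad\text{or}\qquad E(u-\eta)+\st(u)E(u)+E(u+\eta)=0 .
\]
\end{lemma}

\begin{lemma}\label{Lcom}
The operators $\cA$ and $s_0\cA s_0$ commute.
\end{lemma}

\begin{lemma}\label{Lgen}
Let all parameters be generic and let $\Lambda$ be an eigenvalue of $t$. Let $f$ be a function such that $\Lambda f$ is entire. Then $f=0$ in each of the following cases.
\begin{itemize}
\item[\rm(a)] $L$ is odd, $f$ is scalar and $\Gamma$-periodic, and $f(\xi_m-\eta)+f(\xi_m)=0$ for all $m$.
\item[\rm(b)] $L$ is even, $f$ takes values in $\End(\mC^2)\otimes\cV$, $\tr_0f=0$, the shift by $\gamma$ conjugates $f$ by $\sigma_\gamma$ in the space $0$, and $f(\xi_m-\eta)+\cT(\xi_m)f(\xi_m)=0$ for all $m$.
\end{itemize}
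For $L=0$ the parameters $\tau,\eta$ need not be generic.
\end{lemma}

\subsection{Proof of existence and uniqueness in Theorem \ref{th1}}

By (\ref{Tp}), the conditions
\begin{equation}\label{star}
\cA\Psi=\Psi,\qquad \tr_ns_{n-1}\cdots s_0\Psi=\cD_n(u_0,\dots,u_{n-1})
\end{equation}
imply
\begin{equation}\label{inh}
\Psi(u-\eta)+\cT(u)\Psi(u)=1\otimes v,\qquad v=\cD_n(u_1,\dots,u_n).
\end{equation}
By Lemma \ref{Luni}, at most one factorized $\Psi$ with $N_\gamma\Psi=0$ satisfies (\ref{inh}). This proves uniqueness.

For existence start from $\cD_0=1$ and $\cD_1=\frac12$. Suppose that $\cD_0,\dots,\cD_n$ satisfy the four conditions.

\paragraph{Solution of (\ref{inh}).} Put $v'=\cD_{n-1}(u_2,\dots,u_n)$, $\rho_1=X(v')$ and $\nu_1=\Xi(v)$. Define $\rho_j,\nu_j$ in the same way after moving $u_j$ to the place of $u_1$. This is allowed because $s_1,\dots,s_{n-1}$ fix $v$ and intertwine $\cT$. We look for
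\begin{equation}\label{rec}
\widehat\Psi(u)=C(u)+\sum_{j=1}^n\sum_{a=0}^2\varpi_a(u-u_j)\rho_j^{(a)},
\end{equation}
where $C$ contains no symbols involving $u$. Each monomial in the other symbols is treated separately. By (\ref{GG}), equation (\ref{inh}) reads
\begin{equation}\label{C}
C(u)+C(u-\eta)=G(u-\eta)(1\otimes v)-\sum_{j,a}p_a(u-u_j)\rho_j^{(a)} .
\end{equation}

Conditions (E) and (R) give $\mu_-(1\otimes v)=1\otimes v'-v$, $\pi(1\otimes v)=1\otimes v'$ and $\mu_+(1\otimes v)=v$. By Lemma \ref{Lres}, the residues of the right side of (\ref{C}) at $u_j+k\eta$, $k=-1,0,1,2$, are
\[
-\tfrac14\rho_j,\qquad \nu_j-\tfrac14\rho_j,\qquad \tfrac14\rho_j,\qquad \tfrac14\rho_j-\nu_j .
\]
The left side has the same residues if $C$ has simple poles at $u_j+k\eta$, $k=-1,0,1$, with residues
\begin{equation}\label{rjk}
r_{j,-1}=-\tfrac14\rho_j,\qquad r_{j,0}=\nu_j,\qquad r_{j,1}=\tfrac14\rho_j-\nu_j .
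\end{equation}
The function
\[
C_*(u)=\sum_{j,k,a}(\delta_a\log\theta)(u-u_j-k\eta)\,r_{j,k}^{(a)}
\]
has these poles. It is equivariant up to additive polynomials in $u$, and it lies in $\cU$ by the heat equation for $\theta$. The right side of (\ref{C}) is equivariant. Hence $C_*$ satisfies (\ref{C}) up to an entire function from $\cU$, which is a polynomial by Lemma \ref{LU}(a).

The map $f(u)\mapsto f(u)+f(u-\eta)$ is a bijection on polynomials. So adding a polynomial to $C_*$ gives a solution $C$ of (\ref{C}). The polynomial $C(u+\gamma)-(1-N_\gamma)C(u)$ is in the kernel of the same map, so $C$ is equivariant. All steps are meromorphic in $u_1,\dots,u_n$. We have obtained a factorized solution $\Psi$ of (\ref{inh}) with $N_\gamma\Psi=0$.

\paragraph{Condition (Q).} Multiply (\ref{inh}) at the point $u+\eta$ by $\cT(u)^\#$, and add (\ref{inh}) at $u$:
\[
\Psi(u-\eta)+\st(u)\Psi(u)+\Psi(u+\eta)=1\otimes v+\cT(u)^\#(1\otimes v).
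\]
Taking $\tr_0$, we see that $\tr_0\Psi-v$ satisfies the second equation of Lemma \ref{Luni}. Thus $\tr_0\Psi=v$. Then (\ref{inh}) gives $\tr_0(\cT\Psi)=v$, and (\ref{star}) follows.

\paragraph{Conditions (P), (R), (E).} Equation (\ref{inh}) is invariant under $s_1,\dots,s_{n-1}$ and under conjugation by $\sigma_a^{\otimes(n+1)}$. It is also invariant under the shift $u_j\to u_j+\gamma$ combined with conjugation by $\sigma_\gamma$ in the space $j$. By uniqueness $\Psi$ has these symmetries. Together with $N_\gamma\Psi=0$ they give (P). Applying $\tr_n$ to (\ref{inh}), and using (\ref{Tp}) and Lemma \ref{Luni}, we get $\tr_n\Psi=\cD_n(u_0,\dots,u_{n-1})$. So (R) holds.

It remains to show that $s_0\Psi=\Psi$. The expression $\Psi'=s_0\cA s_0\Psi$ is factorized and satisfies (P). By Lemma \ref{Lcom} it is fixed by $\cA$. Since $\cA$ commutes with $s_1,\dots,s_{n-1}$ and with $\tr_n$,
\[
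\tr_ns_{n-1}\cdots s_0\Psi'=\cA\tr_ns_{n-1}\cdots s_0\Psi=\cA\cD_n=\cD_n .
\]
So $\Psi'$ satisfies (\ref{star}), and $\Psi'=\Psi$. This means that $s_0\Psi$ is fixed by $\cA$. Also
\[
\tr_ns_{n-1}\cdots s_0(s_0\Psi)=\tr_n\Psi=\cD_n .
\]
Thus $s_0\Psi$ satisfies (\ref{star}) as well, and $s_0\Psi=\Psi$. We put $\cD_{n+1}=\Psi$. \qed

\subsection{Proof of Theorem \ref{th2} and of formula (\ref{main})}

Let the parameters be generic, and let $\cD_n[\omega]$ denote the result of the substitution. By (P) and (R), $D_1=\frac12$. Assume that $D_k=\cD_k[\omega]$ for $k\le n$, and put
\[
E=D_{n+1}-\cD_{n+1}[\omega].
\]
By Lemmas \ref{Ldis} and \ref{Lom}, $E$ satisfies (P) and (E), and
\begin{equation}\label{Eeq}
\tr_0E=0,\qquad E(\xi_m-\eta)+\cT(\xi_m)E(\xi_m)=0 .
\end{equation}

We keep the notation $v,v',\rho_j,\nu_j$ after the substitution. From (\ref{qdet}), from (E) and (R), and from $ba=\tr(a)\,b-ba^\#$ we obtain
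\begin{gather*}
\mu_-D_{n+1}(u_1-\eta,u_1,\dots)=Y(u_1)\,1\otimes v',\qquad \pi D_{n+1}(u_1,u_1,\dots)=v,\\
\mu_+D_{n+1}(u_1+\eta,u_1,\dots)=v-Y(u_1+\eta)\,1\otimes v' .
\end{gather*}
By Lemma \ref{Lres}, the residues of $\widehat D_{n+1}$ at $u_j-\eta$, $u_j$, $u_j+\eta$ are therefore
\[
-Y(u_j)\rho_j,\qquad \nu_j,\qquad Y(u_j+\eta)\rho_j-\nu_j .
\]
By (\ref{rjk}) and Lemma \ref{Lom}, the function (\ref{rec}) with $\omega$ in place of $\varpi$ has the same residues. Since $\widehat E$ is equivariant, $\Lambda(u)\widehat E(u)$ is entire.

\paragraph{Odd $L$.} By (\ref{GG}) and (\ref{Eeq}), $\widehat E(\xi_m-\eta)+\widehat E(\xi_m)=0$. Each function $N_\gamma\widehat E(u)$ is $\Gamma$-periodic in $u$, so it vanishes by Lemma \ref{Lgen}(a). Then $\widehat E$ itself is $\Gamma$-periodic, and it vanishes for the same reason.

\paragraph{Even $L$.} The matrix $E(u)$ is the value of the solution $\widehat E(u)\in\cS$ at $z=u$. Hence $\Lambda E$ has at most simple poles in $u$, located in $u_j+\Gamma$. Let $Z$ be the residue of $E$ at $u=u_1$. Since $\check R(0)=1$, the relation $s_0E=E$ gives $-Z=Z$. So this pole is absent, and by (E) and (P) so are the others. Now $E=0$ by (\ref{Eeq}) and Lemma \ref{Lgen}(b).

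\medskip
This proves Theorem \ref{th2} for generic parameters. For odd $L$ all multiplicities are even, because $\sigma_1^{\otimes L}$ and $\sigma_3^{\otimes L}$ anticommute. So for either parity, an eigenvalue of the least possible multiplicity does not split under a small change of parameters, and its projector varies continuously. The statement on nondegenerate states follows by continuity.

Finally take the empty chain, $L=0$. Here $D_n=2^{-n}$ and $\omega_a=0$, so the constant term of $\cD_n$ is $2^{-n}$. By (\ref{rec}) and (E), the part of $\cD_n$ containing the symbols of the pair $i<j$ is $\Omega_{ij}(\cD_{n-2})$. Iteration gives (\ref{main}) and completes the proof of Theorem \ref{th1}. \qed

\subsection{Proof of the Corollary}

Consider a ring of length $L$ with all $\xi_m=0$. Approach its parameters by generic real ones. Along a subsequence, the orthogonal projectors onto the joint eigenspaces of $t(u)$ converge. Their limits sum to the identity and define states $\langle\cdot\rangle_\alpha$ which satisfy (\ref{main}). As $t(0)$ is the cyclic shift, these states are translation invariant. As $H=t(0)^{-1}t'(0)$, the Gibbs state of the ring is a convex combination $\sum_\alpha w_\alpha\langle\cdot\rangle_\alpha$.

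By (\ref{inv}), $\langle A\rangle_\alpha=\tr\bigl(A\,D_n(0,\dots,0)\bigr)$. By (\ref{X}) and Lemma \ref{LK}, the coefficients in (\ref{main}) become holomorphic near the origin after multiplication by $\prod_{i<j}(u_i-u_j)$. Put $u_j=j\epsilon$ and take the constant term in $\epsilon$. This expresses $\langle A\rangle_\alpha$ as a polynomial $\mathcal P_A$ in the numbers $\partial_u^k\partial_v^l\omega_a(0,0)$ with $k+l\le n(n-1)/2$. The polynomial depends neither on $L$ nor on $\alpha$.

For large $L$ these numbers are expectations of local operators $O^{kl}_a$ independent of $L$. The argument is of the same kind as L\"uscher's \cite{Lu}. Write
\[
D_2(u,v)=\bigl\langle t(u)^{-1}T_0(u)\cdot T_1(v)t(v)^{-1}\bigr\rangle,
\]
and give the $m$-th $R$-matrix in $T_1(v)$ and in $t(v)$ its own argument $v_m$. If $v_m=v_{m'}=0$ with $m<m'$, the $R$-matrices between these two sites form a common right factor of $T_1$ and $t$. This factor cancels in $T_1t^{-1}$. A monomial of degree $l$ misses one of the first $l+1$ variables and one of the last $l+1$. So the Taylor coefficient of order $l$ of $T_1t^{-1}$ is a fixed operator on these $2l+2$ adjacent sites of the ring. The same holds for $t^{-1}T_0$, with a common left factor.

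By \cite{Ar}, a translation invariant chain with finite range interaction has a unique equilibrium state at each $\beta$. It is the limit of the Gibbs states of rings, and its correlations decay with distance. We finish with the variance estimate of \cite{BKL}. Let $B$ be a self-adjoint local operator, and let $B_r$ be the average of $r$ consecutive translates of $B-\langle B\rangle_\beta$. The Cauchy--Schwarz inequality gives
\[
\limsup_{L\to\infty}\sum_\alpha w_\alpha\bigl|\langle B\rangle_\alpha-\langle B\rangle_\beta\bigr|^2\le\langle B_r^2\rangle_\beta ,
\]
and the right side tends to zero as $r\to\infty$. Hence we can choose $\alpha=\alpha(L)$ so that the expectations of $A$, and of the finitely many $O_a^{kl}$ involved, converge to their thermal values. The polynomial identity passes to this limit, and then to the limits $\beta\to\pm\infty$. \qed

\subsection{Examples}\label{ex}

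\paragraph{Example. $n=2,3,4$.} Formula (\ref{main}) reads
\begin{gather*}
D_2=\tfrac14+\Omega_{12}(1),\qquad D_3=\tfrac18+\tfrac12(\Omega_{12}+\Omega_{13}+\Omega_{23})(1),\\
D_4=\tfrac1{16}+\tfrac14\sum_{i<j}\Omega_{ij}(1)+(\Omega_{12}\Omega_{34}+\Omega_{13}\Omega_{24}+\Omega_{14}\Omega_{23})(1).
\end{gather*}

\paragraph{Example. The rational analogue.} As a check of the normalization, take $R(x)=x+P$, $\eta=1$ and one point $u_1=0$. On traceless matrices
\[
\st(z)=\frac{2z^2}{z^2-1},\qquad K(z,u)=\frac13\Bigl(\frac{z^2-1}{u}-\frac{u^2-1}{z}\Bigr).
\]
Then (\ref{X}) gives $D_2=\frac14+\frac16(1-x^2)\,\omega_0\sum_{a=1}^3\sigma_a\otimes\sigma_a$, where $x$ is the difference of the arguments. This agrees with (\ref{om}). The rational form of the third rule in (\ref{rules}) has the even solution
\[
\omega_0(x)=\frac1{2(1-x^2)}+\sum_{k\ge1}\frac{(-1)^k\,2k}{k^2-x^2}.
\]
It gives $\langle\sigma_3\otimes\sigma_3\rangle=(1-4\log2)/3$, which is Hulth\'en's value for the XXX ground state.

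\medskip
For a nondegenerate state of the homogeneous chain, (\ref{inv}) and first order perturbation theory give
\[
\omega_a(x,0)=\delta_a\log\bigl(\Lambda(x)^{1/L}\det R(x)^{-1/4}\bigr).
\]
In the ground state of the infinite lattice, $\omega_a(u,v)$ is expected to depend on $u-v$ only. It then consists of logarithmic derivatives of the partition function per site, as in \cite{B8}. We do not prove this property of $D_2$, and none of our results uses it.

\appendix
\section{Appendix: elliptic functions}

\paragraph{The ring $\cU$.} This ring is stable under all shifts, because $\zeta(z+c)-\zeta(z)$ is elliptic. The poles of an element of $\cU$ lie in finitely many cosets of $2\Gamma$. So each progression $c+\mZ\eta$ contains finitely many of them.

\begin{lemma}\label{LU}
\begin{itemize}
\item[\rm(a)] An entire function in $\cU$ is a polynomial.
\item[\rm(b)] A $2\eta$-periodic function in $\cU$ is constant.
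\item[\rm(c)] A function in $\cU$ which vanishes at $c+k\eta$ for all large $k$ is zero.
\item[\rm(d)] If $f$ is meromorphic and $f(z+2)-f(z)$, $f(z+2\tau)-f(z)$ are $2\Gamma$-periodic, then $f\in\cU$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) The function grows polynomially on a periodic grid of lines avoiding the poles of its coefficients. Apply the maximum principle and Liouville's theorem.

(b) Such a function has no poles, so (a) applies.

(c) These functions form an ideal stable under the shift by $\eta$. Suppose that it is not zero. Order the monomials $z^i\zeta^j$ lexicographically. Take a nonzero $f$ in the ideal, written with the least possible leading monomial and with leading coefficient $1$. Then $f(z+\eta)-f(z)$ involves only smaller monomials, so it vanishes. By (b), $f$ is constant, hence zero. This is a contradiction.

(d) Subtract from $f$ a suitable combination of $z$ and $\zeta$ with $2\Gamma$-periodic coefficients. The remainder is $2\Gamma$-periodic.
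\end{proof}

\paragraph{Intertwining vectors.} The even vector function $\phi(z)=\bigl(\theta_3(\frac z2|\frac\tau2),\,\theta_4(\frac z2|\frac\tau2)\bigr)$ is, up to a constant factor, the only entire solution of
\[
\phi(z+1)=\sigma_1\phi(z),\qquad \phi(z+\tau)=e^{-\pi i\tau/2-\pi iz}\sigma_3\phi(z).
\]
It satisfies Baxter's relations \cite{Bax73}
\begin{equation}\label{irf}
\begin{aligned}
R(x)\,\phi(c+\eta)\otimes\phi(x-c)&=[x+\eta]\,\phi(c)\otimes\phi(x-c-\eta),\\
R(x)^\#\,\phi(c)\otimes\phi(x-c)&=[x]\,\phi(c+\eta)\otimes\phi(x-c+\eta).
\end{aligned}
\end{equation}
Indeed, the first left side vanishes at $x=-\eta$. After division by $[x+\eta]$, it transforms in the second factor like $\phi(x-c-\eta)$. Its value at $x=0$ then fixes the first factor. The second relation follows from the first by the substitution $(x,c)\to(-x-\eta,-c-\eta)$.

\section{Appendix: proofs of the lemmas}

\subsection*{Proof of Lemma \ref{Ldis}}

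Conditions (P), (E), (R) follow from the quasi-periodicity of $R$, the $RTT$ relation and the definition of a state. For the last statement we may take $u=\xi_1$.

Put $T_U=\prod_{j=1}^nT_j(u_j)/\Lambda(u_j)$. By (\ref{Rp}) we can write $T_U=BM_{\mathbf1}^{-1}$. Here $M_{\mathbf1}$ is $M$ with the space $0$ replaced by $\mathbf1$, and $B$ acts trivially in the spaces $0$ and $\mathbf1$. Let $Z=\langle BP_{0\mathbf1}\rangle$. The $RTT$ relation and (\ref{inv}) give
\begin{gather*}
MD_{n+1}(\xi_1,\dots)M^{-1}=\langle T_UP_{0\mathbf1}\rangle=ZM^{-1},\\
D_{n+1}(\xi_1-\eta,\dots)^\#=\langle P_{0\mathbf1}T_U\rangle=\langle BM^{-1}P_{0\mathbf1}\rangle .
\end{gather*}
The operators $M^{-1}$ and $P_{0\mathbf 1}$ have only the space $0$ in common. Hence the second line gives $D_{n+1}(\xi_1-\eta,\dots)=Z^\#(M^{-1})^\#$. The first line gives $Z=MD_{n+1}(\xi_1,\dots)$. \qed

\subsection*{Proof of Lemma \ref{Lom}}

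By (P), $D_2$ lies in the commutative algebra spanned by the $\sigma_a\otimes\sigma_a$, and so does $R$. Thus (E) says that $D_2(u,v)=D_2(v,u)$. By (\ref{Rp}), $\chi_a(-x)=\varepsilon_a\chi_a(x)$. The shift of $x$ by $\gamma$ takes $\delta_a$ to $\delta_a+\gamma_a\delta_0$, and $\chi_a$ is unchanged if $R$ is multiplied by a scalar function. This proves the first two relations.

Put $x=\xi_m-v$, $\widetilde R(x)=R(-x)$ and $\varrho=R\widetilde R$. All $\delta_a$ commute with the shift $x\to x-\eta$. We have $(R(x)^{-1})^\#=-R(x-\eta)/\varrho$ and $R(x-\eta)^\#=-\widetilde R(x)$. Lemma \ref{Ldis} and the identity $\tr(A^\#B)=\tr(AB^\#)$ now give
\begin{align*}
\tr\bigl((R^{-1}\delta_aR)(x-\eta)\,D_2(\xi_m-\eta,v)\bigr)&=\varrho^{-1}\tr\bigl(R\,\delta_a\widetilde R\;D_2(\xi_m,v)\bigr)\\
&=\delta_a\log\varrho-\tr\bigl((R^{-1}\delta_aR)(x)\,D_2(\xi_m,v)\bigr).
\end{align*}
Subtracting the determinant terms gives the third relation.

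The eigenvalue of $R$ on the image of $P^-$ has a simple zero at $x=\eta$. The other three eigenvalues have simple zeros at $x=-\eta$. So $\chi_0$ has the residues $\pm(P^--\frac14)$ at $x=\pm\eta$. The fields $\delta_1,\delta_2$ are tangent to these two divisors, so $\chi_1,\chi_2$ are regular there. Finally, by (\ref{qdet}), $\tr(P^-D_2(u,v))$ equals $Y(v)$ at $u=v-\eta$ and $Y(v+\eta)$ at $u=v+\eta$. \qed

\subsection*{Proof of Lemma \ref{LK}}

Uniqueness follows from Lemma \ref{LU}(c). For $n=0$ take $K=(z-u)/\eta$. For $n\ge1$ we first study an arbitrary chain (\ref{T}) of length $L=2n$. The idea is the known Wronskian form of fused transfer matrices, see \cite{KLWZ}.

\emph{Step 1.} Define $W_0=0$, $W_1=d(u+\eta)$ and
\begin{equation}\label{W}
d(z)W_{k+1}=t(z)W_k-d(z+\eta)W_{k-1},\qquad z=u+k\eta .
\end{equation}
We claim that all $W_k$ are holomorphic in $u$ and in the parameters. By induction it suffices to show, for generic parameters, that the right side vanishes at $z\in\xi_m+\Gamma$. For $k=1$ this is clear. For $k\ge2$ the preceding relation reads $d(z-\eta)W_k=t(z-\eta)W_{k-1}$ at such a point, and the claim follows from (\ref{inv}).

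\emph{Step 2.} Following \cite{Bax73}, take signs $\kappa_m=\pm1$ with zero sum and numbers $c_0,\dots,c_L$ with $c_{m-1}=c_m+\kappa_m\eta$. Put $y(z)=\bigotimes_m\phi(z-\xi_m-\kappa_mc_m)$. Apply $T_0(z)$ and $T_0(z)^\#$ to $\phi(c_0)\otimes y(z)$, use (\ref{irf}), and add the results:
\begin{equation}\label{y}
t(z)y(z)=d(z+\eta)y(z-\eta)+d(z)y(z+\eta).
\end{equation}
Summing $c_{m-1}^2-c_m^2$ gives $\sum\kappa_mc_m=-n\eta$. Therefore
\begin{equation}\label{yper}
y(z+1)=\sigma_1^{\otimes L}y(z),\qquad y(z+\tau)=e^{-\pi i(n\tau+2nz+n\eta-\sum\xi_m)}\sigma_3^{\otimes L}y(z).
\end{equation}
At $\eta=0$ and $\xi_m=0$, the vectors $y(z)$ span the zero weight spaces of generic maximal tori of $SL_2$ in $(\mC^2)^{\otimes2n}$. Every irreducible summand has a vector of weight zero, so they span the whole space. Hence they span it for generic parameters too.

\emph{Step 3.} Let $\mathcal H$ be the finite-dimensional space of matrix functions $F_0+zF_1+F_2'$, where the $F_i$ are entire and their columns obey (\ref{yper}). We seek $W\in\mathcal H$ with
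\begin{equation}\label{interp}
W(u+k\eta)=W_k,\qquad k\ge0 .
\end{equation}
First let $u$ be generic and the parameters generic and real. Then $t(z)$ and the $\sigma_a^{\otimes L}$ are simultaneously diagonalizable, and we treat one joint eigenvalue at a time. Pairing a left eigenvector with a suitable $y$ gives a nonzero scalar solution $Q$ of (\ref{y}) and (\ref{yper}). By (\ref{W}), the corresponding eigenvalue of $W_k$ is
\[
Q(u)Q(u+k\eta)\sum_{i=0}^{k-1}e(u+i\eta),\qquad e(z)=\frac{d(z+\eta)}{Q(z)Q(z+\eta)} .
\]
The function $e$ is $\Gamma$-periodic. On any progression with step $\eta$, take $u$ and $u+k\eta$ far out on opposite sides of all zeros of $Q$. By Step 1, the polar parts of $e$ along this progression add up to zero. Hence $e(z)=g(z+\eta)-g(z)$, where $g$ is a linear combination of $z$ and of shifts of $\zeta$ and its derivatives.

The function $Q(u)Q(z)\bigl(g(z)-g(u)\bigr)$ interpolates the eigenvalues of $W_k$. It is entire in $z$. Indeed, for large $k$ the product $Q(z-k\eta)Q(z)\bigl(g(z)-g(z-k\eta)\bigr)$ is regular at a given point by Step 1, while $Q(z-k\eta)\ne0$ and $g(z-k\eta)$ is regular there. Since $g(z+\gamma)-g(z)$ is constant, these functions assemble into an element of $\mathcal H$.

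\emph{Step 4.} The spaces $\mathcal H$ form a holomorphic vector bundle over the connected space of all parameters with $\eta\notin\Gamma$. By Step 3, the minors of size $\dim\mathcal H+1$ of the augmented matrix of the linear system (\ref{interp}) vanish for real parameters. Hence they vanish identically. For $\eta\notin\mathbb Q+\tau\mathbb Q$ the system has rank $\dim\mathcal H$. This follows from Lemma \ref{LU}(c), applied after division by a scalar theta function. So (\ref{interp}) has a unique solution $W(z,u)$, holomorphic in $u$ and in the parameters.

Now specialize to the chain in (\ref{Tad}). There $d(z)=h(z)h(z-\eta)$, $\sum\xi_m=2\sum u_j+n\eta$, and $\Sigma_\gamma=(-1)^n\sigma_\gamma^{\otimes2n}$ for $\gamma=1,\tau$. Thus (\ref{yper}) says that $N_\gamma(y/h)=0$. The function $K=W(z,u)/h(z)h(u)$ lies in $\cU$, is annihilated by all $N_\gamma N_{\gamma'}$, and has the required initial values. It satisfies (\ref{TQ}) at $z=u+k\eta$ for $k\ge1$, hence everywhere by Lemma \ref{LU}(c). \qed

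\subsection*{Proof of Lemma \ref{Lres}}

Denote the three residues by $g_-,g_0,g_+$. The function $G$ is regular at $u_1\pm2\eta$, so (\ref{GG}) gives
\[
g_-=G(u_1-2\eta)\res_{u=u_1-\eta}\cT(u),\qquad g_+=G(u_1+2\eta)\res_{u=u_1+\eta}\cT(u)^\# .
\]
By (\ref{Tad}), the rightmost factors in these residues are proportional to $P_{01}^-$ and to $1-P_{0\bar1}$. They act as
\[
a\otimes b\mapsto P^-(b^\#a\otimes1),\qquad a\otimes b\mapsto P(ba\otimes1).
\]
Hence $g_\pm=-\Xi_\pm\mu_\pm$ for some linear maps $\Xi_\pm$.

At $u=u_1$ we have $M=P_{01}M_1$, and the definition of $\cT$ gives
\[
\cT(u_1)Z=P_{01}\pi(Z),\qquad \cT(u_1)^\#Z=(1-P_{01})\pi(Z).
\]
Here $\pi(Z)$ acts trivially in the space $1$. Next, $\mu_-(P(a\otimes1))=\mu_+((1-P)(a\otimes1))=-a$. Taking residues in (\ref{GG}) at $u_1$, we get $g_0=\Xi_-\pi=\Xi_+\pi$. The map $\pi$ is surjective, so $\Xi_-=\Xi_+$. Finally $\Xi(1\otimes c)=-g_-(1\otimes1\otimes c)$, which is (\ref{X}) by the definition of $G$. \qed

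\subsection*{Proof of Lemma \ref{Luni}}

Consider the first equation. Fix a monomial in the symbols not involving $u$. Its coefficient in $E$ has the form $B(u)+\sum_{j,a}\varpi_a(u-u_j)Z_{j,a}(u)$. The condition $N_\gamma E=0$ gives
\[
N_\gamma B=N_\gamma Z_{j,1}=N_\gamma Z_{j,2}=0,\qquad Z_{j,a}=Z_{j,0}^{(a)} .
\]
So all these functions lie in $\cU$. The equation gives $Z_{j,a}\in\cS$ and
\[
\widehat B(u)+\widehat B(u-\eta)=-\sum_{j,a}p_a(u-u_j)Z_{j,a}.
\]
Add the residues at $u_j+k\eta$, $k\in\mZ$, with the signs $(-1)^k$. The left side gives zero, since $\widehat B$ has finitely many poles on this progression. The right side gives $2Z_{j,0}$. Thus all $Z_{j,a}$ vanish. Then $\widehat B(u-\eta)=-\widehat B(u)$, and $\widehat B=0$ by Lemma \ref{LU}(b).

For the second equation, the pair $(E(u),-E(u-\eta))$ satisfies the first one with $\cT(u)$ replaced by $\left(\begin{smallmatrix}0&1\\-1&\st(u-\eta)\end{smallmatrix}\right)$. The corresponding system (\ref{first}) is equivalent to (\ref{TQ}), which has a full set of solutions in $\cU$ by Lemma \ref{LK}. So the same proof applies. \qed

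\subsection*{Proof of Lemma \ref{Lcom}}

Put $\bar R(x)=R(x)/[x+\eta]$, so that $\bar R(x)\bar R(-x)=1$. Consider functions of $z_1,\dots,z_N$ with values in $(\mC^2)^{\otimes N}$. Let the $i$-th transposition apply $P\bar R(z_i-z_{i+1})$ in the factors $i,i+1$ and exchange the two variables. Let the rotation move the last factor and the last variable to the first place, subtracting $2\eta$ from that variable. These operators define an action of the extended affine symmetric group $\mZ^N\rtimes S_N$. This is the compatibility of the qKZ equations \cite{FR,Ch}.

Take $N=2n+2$, with the spaces in the order $0,\dots,n,\bar n,\dots,\bar0$ and the variables $u_j$ and $\bar u_j$. The substitutions $(u_j,\bar u_j)\mapsto(\bar u_j-2\eta,u_j)$ define commuting elements $g_j$ of the group. They preserve the locus where all $\bar u_j=u_j+\eta$. They can be restricted to it, because they involve no $R$-matrix between a space and its barred partner.

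On this locus, regard $\Psi\prod_{i<j}[u_i-u_j]$ as a vector function, as in (\ref{Tad}). The operation $\#$ becomes $-P_{0\bar0}$, so by (\ref{Tad}) the operator $\cA$ becomes $-g_0$. The operator $s_0$ becomes minus the product of the transpositions of $0,1$ and of $\bar1,\bar0$. Therefore $s_0\cA s_0$ becomes $-g_1$, which commutes with $-g_0$. This is an identity between products of $R$-matrices, so it also holds on factorized expressions. \qed

\subsection*{Proof of Lemma \ref{Lgen}}

The function $F=\Lambda f$ belongs to a finite-dimensional space of theta functions and satisfies
\begin{equation}\label{lin}
\Lambda(\xi_m)F(\xi_m-\eta)+\Lambda(\xi_m-\eta)\cT(\xi_m)F(\xi_m)=0,\qquad m=1,\dots,L,
\end{equation}
with $\cT=1$ in case (a). Call $\Lambda$ \emph{bad} if this system has a nonzero solution. This is a closed analytic condition. We show by induction from $L-2$ to $L$ that a generic chain has no bad eigenvalue.

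For $L=0$ the function $f$ is entire and $2\Gamma$-periodic, hence constant. It commutes with the Pauli matrices in the space $0$ and $\tr_0f=0$, so $f=0$. For $L=1$ the function $f$ has at most one simple pole on $\mC/\Gamma$. So it is constant, and $2f=0$.

Let $L\ge2$. Fix all parameters except $\xi_1$ at generic values. The pairs $(\xi_1,\Lambda)$ form a finite branched cover of the $\xi_1$-line. Suppose that some of its irreducible components consist of bad points, and let $r\ge1$ be their total degree. Their union is preserved by the shifts of $\xi_1$ by $\Gamma$. Let $\Pi(\xi_1)$ be the product of the values $\Lambda(\xi_1)$ over these $r$ sheets.

The formula for $t(\xi_1)$ shows that $\Pi$ is entire and has the multipliers of $\prod_{l\ge2}\theta(\xi_1-\xi_l+\eta/2)^r$. It also shows that the zeros of $\Pi$ lie in $\xi_l\pm\eta+\Gamma$. Suppose that all of them lie at the points $\xi_l-\eta$ modulo $\Gamma$, with multiplicities $\alpha_l$. The sum rule for the zeros of a theta function gives
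\[
\sum_{l\ge2}(\alpha_l-r)\xi_l-\tfrac12r(L-1)\eta\in\Gamma,
\]
which is false for generic parameters. So, after reordering the sites $\mathbf2,\dots,\mathbf L$, there is a bad eigenvalue at $\xi_1=\xi_2+\eta$ with $\Lambda(\xi_1)=0$.

At this point the image of $P^-_{\mathbf{12}}$ is invariant under $t(u)$. On it $t(u)$ acts as $[u-\xi_2+\eta][u-\xi_2-\eta]$ times the transfer matrix of the sites $\mathbf3,\dots,\mathbf L$. On the quotient by this subspace $t(\xi_1)$ is generically invertible, because after rescaling it tends to $1+P_{\mathbf{12}}$ as $\eta\to0$. Hence
\[
\Lambda(u)=[u-\xi_2+\eta][u-\xi_2-\eta]\,\widetilde\Lambda(u),
\]
where $\widetilde\Lambda$ is an eigenvalue for the shorter chain. Since $\xi_2$ is generic, $\widetilde\Lambda(\xi_2)\ne0$. The equations (\ref{lin}) with $m=1,2$ now say that $F(\xi_2\pm\eta)=0$. Dividing $F$ by $[u-\xi_2+\eta][u-\xi_2-\eta]$ shows that $\widetilde\Lambda$ is bad. This contradicts the induction hypothesis. \qed

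\end{document}
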